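\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\bps}{\mathfrak b}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\TT}{\widehat T}
\newcommand{\Dre}{\Delta_{\rm re}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
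\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}

\title{Lie superalgebras and sheaves on fibered threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper extends the correspondences of Du Val and Gabriel from simply laced Lie algebras to all basic Lie superalgebras, by passing from surfaces to $ADE$ fibered threefolds. The compound Du Val singularities with a nondegenerate divergence-free semisimple vector field are classified, and their list turns out to be Kac's list. For example, $F(4)$ and $G(3)$ correspond to $x^2+y^3+yz^2w=0$ and $x^2+y^3+z^3w^2=0$. Crepant resolutions correspond to Borel subalgebras, flops to odd reflections, and stable sheaves on the exceptional fibre to indivisible positive roots. The BPS Lie algebra of these sheaves is the positive part of the superalgebra.
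\end{abstract}

\maketitle

\section*{Introduction}

Our aim is to find the singularities whose holomorphic $D$-branes are governed by Lie superalgebras. For simply laced Lie algebras the answer is classical. The singularities are those of Du Val, the exceptional curves are the simple roots, Gabriel's theorem supplies the other positive roots, and a Hall algebra supplies the bracket. Cachazo--Katz--Vafa \cite{ckv} proposed a version of Gabriel's theorem for Calabi--Yau threefolds fibered in $ADE$ surfaces, in terms of $N=1$ $ADE$ quivers; see also \cite{zhu}. For fibrations without monodromy, Szendr\H oi \cite{sz} derived these quivers from the sheaf theory of the threefold. In all of this work, the Lie theory is that of the surface fibre.

We show that a natural class of $ADE$ fibered threefolds, most of them with monodromy, has a Lie theory of its own. The class is defined by a single geometric condition: the singularity carries a nondegenerate semisimple vector field preserving the holomorphic volume form. Theorem~\ref{thm:list} lists these singularities. The main result, Theorem~\ref{thm:main}, shows that they correspond to the basic Lie superalgebras, the simple Lie algebras included. The superalgebra is constructed from sheaves on a crepant resolution. Its Cartan matrix is an equivariant intersection matrix, and the three colours of nodes in its Dynkin diagram are the three possible normal bundles of an exceptional curve. The different Dynkin diagrams of one superalgebra come from the different resolutions of one singularity.

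Two cases of this dictionary are known, and both are toric. The singularity $xy=z^mw^n$ has been related to $\gl(m|n)$, and $\C^3/(\Z/2)^2$ to $D(2,1;\alpha)$, in the study of quiver Yangians and cohomological Hall algebras \cite{ly,rsyz,nw}. That monodromy folds Dynkin diagrams goes back to Slodowy \cite{sl}. Starting from the Lie-theoretic side, quivers have been attached to non-simply laced Lie algebras in \cite{yz} and to superalgebras in \cite{bao}; very recently Negu\c t \cite{ne} has given quivers with potential for quantum affine superalgebras. Restrictions of Weyl arrangements were related to generalized root systems in \cite{cl}. Equations like ours are also familiar in F-theory as collisions of Kodaira fibres; see for example \cite{ek}. To our knowledge, the classification, and the correspondence with singularities for the orthosymplectic series, $F(4)$ and $G(3)$, are new.

We treat the finite quiver, that is, sheaves with no cohomology. Adding the affine node should lead to affine superalgebras, but we prove nothing about that here.

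Section~\ref{sec:lie} recalls the Lie theory, and Section~\ref{sec:defs} introduces the singularities and their Hall algebras. The results are stated in Section~\ref{sec:res} and proved in Section~\ref{sec:pfs}.

\section{Basic Lie superalgebras and their roots}\label{sec:lie}

A \emph{Cartan datum} is a lattice $L$ with a basis $\alpha_1,\dots,\alpha_r$, a symmetric $\C$-valued bilinear form, and a parity homomorphism $p\colon L\to\Z/2$. We require that $(\alpha_i,\alpha_i)\ne0$ for even $\alpha_i$, and that the graph joining $i$ to $j$ when $(\alpha_i,\alpha_j)\neq0$ is connected.

Take a vector space $\mathfrak h$ of least dimension with independent $\alpha_i\in\mathfrak h^*$ and independent $H_i\in\mathfrak h$ such that $\alpha_j(H_i)=(\alpha_i,\alpha_j)$. Let $\tilde\g$ be the Lie superalgebra generated by the abelian algebra $\mathfrak h$ and elements $e_i,f_i$ of parity $p(\alpha_i)$, subject to
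\[
[H,e_i]=\alpha_i(H)e_i,\qquad [H,f_i]=-\alpha_i(H)f_i,\qquad [f_i,e_j]=-\delta_{ij}H_i .
\]
The $e_i$ generate a free Lie superalgebra $\tilde\n$. The \emph{contragredient} algebra $\g=\n^-\oplus\mathfrak h\oplus\n^+$ is the quotient of $\tilde\g$ by the largest ideal meeting $\mathfrak h$ trivially. We call $\g$ \emph{basic} if it is finite dimensional. By Kac's classification \cite[\S2.5]{kac}, the basic algebras are the simple Lie algebras and
\[
\fsl(m|n)\ (m\neq n),\quad \gl(n|n),\quad \osp(M|2n),\quad D(2,1;\alpha),\quad F(4),\quad G(3).
\]
We use three standard facts about their sets of roots $\Delta\subset L$; see \cite{kac,mu,se}.

\smallskip\noindent
{\bf (R1)} Root spaces are one-dimensional, and isotropic roots are odd. The only proportional pairs of positive roots are the pairs $\beta,2\beta$ with $\beta$ odd and non-isotropic, and $2\beta$ is a root for every such $\beta$. An indivisible root is called \emph{white} if it is even, \emph{grey} if it is isotropic, and \emph{black} otherwise.

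\smallskip\noindent
{\bf (R2)} The chambers cut out by $\Delta$ in $\Hom(L,\mathbb R)$ are the cones dual to the bases of $\Delta$. They correspond to the Borel subalgebras containing $\mathfrak h$. Crossing the wall of a simple root $\alpha$ replaces $\alpha$ by $-\alpha$, and any other simple root $\beta$ by
\begin{equation}\label{eq:refl}
r_\alpha(\beta)=\begin{cases}
\beta-\frac{2(\alpha,\beta)}{(\alpha,\alpha)}\alpha&\text{if }(\alpha,\alpha)\neq0,\\
\beta+\alpha&\text{if }(\alpha,\alpha)=0,\ (\alpha,\beta)\ne0,\\
\beta&\text{if }(\alpha,\alpha)=(\alpha,\beta)=0.
\end{cases}
\end{equation}
For grey $\alpha$ this is called an \emph{odd reflection}.

\smallskip\noindent
{\bf (R3)} The non-isotropic roots form an ordinary, possibly non-reduced, root system $\Dre$. Its type is shown in Table~\ref{tab} below. It determines $\g$, except for the pairs
\[
\{\fsl(m),\fsl(m|1)\},\qquad\{\fsp(2n),\osp(2|2n)\},\qquad\{\fsl(4|2),\osp(6|2)\}
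\]
and the family $D(2,1;\alpha)$. In that family, the norms of the three positive even roots are proportional to $1,\alpha,-1-\alpha$.

\section{Singularities: definitions}\label{sec:defs}

\subsection{The geometry}\label{sec:geom}

A threefold singularity is \emph{compound Du Val} (cDV) if it has a Du Val hyperplane section. Its complete local ring is then $\C[[x,y,z,w]]/(F)$, with $F$ of order two.

\begin{definition}
A vector field on the singularity is \emph{semisimple} if, for suitable coordinates and equation,
\[
\xi=a_x\,x\partial_x+a_y\,y\partial_y+a_z\,z\partial_z+a_w\,w\partial_w,\qquad \xi F=hF,
\]
with complex \emph{weights} $a_x,a_y,a_z,a_w$ and $h\in\C$. It is \emph{divergence-free} if it preserves the residue $\Omega$ of $dx\,dy\,dz\,dw/F$, that is, if $a_x+a_y+a_z+a_w=h$. It is \emph{nondegenerate} if at most one of the four weights is zero.
\end{definition}

Table~\ref{tab} lists examples. In it $m,n\ge0$, and $\fsl(n|n)$ is to be read as $\gl(n|n)$. The weights $a_x,a_y$ are determined by the conditions above, except in the first row, where only their sum is determined.

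\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{lllll}
\hline
$\g$ & $F$ & range & $(a_z,a_w)$ & $\Dre$\\
\hline
$\fsl(m|n)$ & $xy+z^mw^n$ & $m\ge n,\ m+n\ge2$ & $(1,-1)$ & $A_{m-1}+A_{n-1}$\\
$\osp(2m|2n)$ & $x^2+zy^2+z^{m-1}w^{2n}$ & $m\ge1,\ m+2n\ge4$ & $(2,-1)$ & $D_m+C_n$\\
$\osp(2m+1|2n)$ & $x^2+zy^2+z^{m}w^{2n+1}$ & $m+2n\ge2$ & $(2,-1)$ & $B_m+BC_n$\\
$\fsp(2n)$ & $x^2+zy^2+yw^n$ & $n\ge2$ & $(2,-1)$ & $C_n$\\
$D(2,1;\alpha)$ & $x^2+yzw$ & $\alpha\ne0,-1$ & $(1,\alpha)$ & $3A_1$\\
$F(4)$ & $x^2+y^3+yz^2w$ && $(3,-2)$ & $B_3+A_1$\\
$G(3)$ & $x^2+y^3+z^3w^2$ && $(4,-3)$ & $G_2+BC_1$\\
$G_2$ & $x^2+y^3+z^3w$ && $(5,-3)$ & $G_2$\\
$F_4$ & $x^2+y^3+z^4w$ && $(5,-2)$ & $F_4$\\
$E_6$ & $x^2+y^3+z^4$ && $(3,-1)$ & $E_6$\\
$E_7$ & $x^2+y^3+yz^3$ && $(4,-1)$ & $E_7$\\
$E_8$ & $x^2+y^3+z^5$ && $(6,-1)$ & $E_8$\\
\hline
\end{tabular}
\medskip
\caption{Basic Lie superalgebras and their singularities}\label{tab}
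\end{table}

Fix an entry $(\bar X,\xi)$ of the table with $\xi$ nondegenerate, and regard $\bar X=\operatorname{Spec}R$ as a hypersurface in $\C^4$. Put $t=y+z+w$ for $D(2,1;\alpha)$, and $t=z-w$ otherwise. In every row $\{t=0\}$ is a Du Val surface. So $t\colon\bar X\to\mathbb A^1$ is an $ADE$ fibration, in general with local monodromy in the sense of \cite{ckv}.

Let $\TT$ be the largest torus of diagonal matrices preserving $\bar X$. It has rank two or three, and it scales $\Omega$ by a nontrivial character $\kappa$. Let $T\subset\ker\kappa$ be the smallest subtorus whose Lie algebra contains $\xi$. Let $\lambda$ be the one-parameter subgroup of $\TT$ with positive weights for which $t$ is homogeneous; in the first row we also ask that $\deg x=\deg y$. Unqualified weights are eigenvalues of $\xi$, with signs chosen so that the tangent vector $\partial_x$ has weight $a_x$.

We recall some birational geometry \cite{re,kol}, \cite[Theorem 5.35]{km}. A canonical Gorenstein threefold point is cDV if and only if no crepant divisor is centred at it. Let $X'\to\bar X$ be projective, birational and crepant, with $X'$ normal. It follows that $X'$ has cDV singularities, that the fibres have dimension at most one, and that $X'$ is smooth at the generic points of the curves in the central fibre. The map is an isomorphism over the smooth locus of $\bar X$. Every subscheme of the central fibre has $H^1(\cO)=0$. Hence its components are smooth rational curves, two of them meet at most once, and those through a given point have independent tangent lines.

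By a \emph{resolution} we mean a projective crepant resolution $X\to\bar X$. Any two $\Q$-factorial terminalizations are connected by flops, and this also holds over a complete local base. The minimal model program is equivariant for connected groups, so $\TT$ acts on all of them.

Let $X$ be a resolution, with curves $C_1,\dots,C_r$ in the central fibre and normal bundles $N_i$. The action of $\lambda$ retracts $X$ onto the central fibre and gives $X$ an affine paving. Thus $L=H_2(X,\Z)$ has basis $\alpha_i=[C_i]$, and $\operatorname{Pic}X=\Hom(L,\Z)$. Nef line bundles are globally generated \cite[\S3.4]{vdb1}, so any set of the $C_i$ can be contracted.

For $T$-equivariant sheaves $E,E'$ supported on the central fibre, put
\[
(E,E')=-\sum_k(-1)^k\tr\big(\xi\mid\Ext^k(E,E')\big).
\]
By equivariant Riemann--Roch, this is up to sign the equivariant intersection number of the supporting cycles, evaluated at $\xi$. So it defines a symmetric form on $L$.

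\begin{definition}
The \emph{datum of $X$} is the lattice $L$ with this form and the parity $p(\alpha_i)=1+h^0(N_i)$ modulo $2$.
\end{definition}

\subsection{Sheaves, quivers and Hall algebras}\label{sec:hall}

Let $\cC=\cC(X)$ be the abelian category of coherent sheaves which are supported on the central fibre and have no cohomology. Its simple objects are $S_i=\cO_{C_i}(-1)$. Let $Q$ be their Ext quiver. It has $h^0(N_i)$ loops at $i$, and one arrow in each direction whenever $C_i$ meets $C_j$. Linearize the $S_i$, and let $s_{ij}$ be the sum of the weights on $\Ext^1(S_i,S_j)$. Serre duality gives
\begin{equation}\label{eq:form}
(\alpha_i,\alpha_j)=s_{ij}+s_{ji}.
\end{equation}

\begin{lemma}\label{lem:quiver}
\begin{enumerate}
\item The category $\cC$ is equivalent to the category of nilpotent modules over the Jacobi algebra $\Lambda$ of a polynomial potential $W$ on $Q$. The potential has $\TT$-weight $\kappa$, and the arrows can be given positive degrees under $\lambda$.
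\item The objects $E\in\cC$ with $\End E=\C$ have only finitely many classes in $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Van den Bergh's tilting bundle $\cO\oplus\mathcal N_1\oplus\dots\oplus\mathcal N_r$ \cite[\S3.5]{vdb1} is built from line bundles by universal extensions, so it can be built equivariantly on $X$. Let $M=\bigoplus_{i=0}^rM_i$ be its module of sections. The algebra $A=\End_R(M)$ is Cohen--Macaulay over $R$, is $3$-Calabi--Yau, and is derived equivalent to $X$. If $\epsilon_0$ is the idempotent of $M_0=R$, then $\cC$ corresponds to the nilpotent modules over $\Lambda=A/A\epsilon_0A$.

The map $A/tA\to\End_{R/t}(M/tM)$ is an isomorphism away from the origin, and both sides have depth two. So it is an isomorphism. The $M_i/tM_i$ are therefore distinct indecomposable graded Cohen--Macaulay modules over the Du Val ring $R/t$. By the McKay correspondence, $A/tA\cong\epsilon\Pi\epsilon$. Here $\Pi$ is an affine preprojective algebra, and $\epsilon$ is a sum of vertex idempotents which includes $\epsilon_0$. After shifting the gradings of the $M_i$, on a finite cover of $\TT$ if necessary, the $\lambda$-degree on $\epsilon\Pi\epsilon$ is proportional to path length. Hence $A$ is positively graded, with $A_0=\C^{r+1}$.

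A $3$-Calabi--Yau algebra graded in this way is the Jacobi algebra of a homogeneous potential on its Ext quiver. This is the graded form of \cite[Theorems A and B]{vdb2}. The degree of the potential is that of $\Ext^3$ of a simple module, which is the degree of $\Omega$. Apply this to a one-parameter subgroup close to $\lambda$ which separates the finitely many $\TT$-weights of paths of bounded length. The arrows and the potential are then homogeneous for all of $\TT$. Deleting the vertex $0$ gives (1).

For (2) we follow an idea of \cite{vg}. The nilpotent endomorphism $t$ kills $E$, so $E$ is a module over $\epsilon\Pi\epsilon$. Its intermediate extension to $\Pi$ is killed by $\epsilon_0$ and has only scalar endomorphisms. By \cite[Lemma 1]{cb}, the dimension vector of this extension has norm $2-\dim\Ext^1\le2$ in a positive definite lattice. This leaves finitely many possibilities.
\end{proof}

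The Euler form $\chi$ of $Q$ is symmetric, and $\chi(d,d)\equiv p(d)$ modulo $2$. The \emph{cohomological Hall algebra} \cite{ks} is
\[
\cH=\bigoplus_d\cH_d,\qquad \cH_d=H^*_{\GL_d}\big(\Rep_d(Q),(\tr W)^{-1}(1);\C\big),
\]
with degrees raised by $\chi(d,d)$. As $W$ is homogeneous, $\cH_d$ is the cohomology of the perverse sheaf $\varphi$ of vanishing cycles of $\tr W$ on the stack of representations. The product is twisted by a sign $(-1)^{\psi(d,e)}$, where $\psi$ is bilinear and
\begin{equation}\label{eq:psi}
\psi(d,e)+\psi(e,d)\equiv\chi(d,e)+p(d)p(e)\pmod 2 .
\end{equation}
For $\theta\in\Hom(L,\Q)$, stability refers to the slope $\theta(d)/\hgt(d)$, where $\hgt(d)=\sum d_i$. We use the following results.

\smallskip\noindent
{\bf (H1)} \cite[Theorems A and C]{dm} There is a subspace $\bps=\bigoplus\bps_d$ of $\cH$, the BPS cohomology, such that $\cH\cong\operatorname{Sym}(\bps\otimes\C[u])$ as graded super vector spaces, with $\deg u=2$. Each $\bps_d$ is the cohomology of a complex on the coarse moduli space. For $d=\alpha_i$ it is the cohomology of the pair $(\Rep_d(Q),(\tr W)^{-1}(1))$.

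\smallskip\noindent
{\bf (H2)} \cite[Theorem B]{dm} As a graded space, $\cH$ is the tensor product over all slopes of the spaces $\bigoplus\cH^{ss}_d$, defined in the same way from the semistable loci of that slope.

\smallskip\noindent
{\bf (H3)} \cite{dm}, \cite[\S3]{da}, \cite{bd} The $T$-equivariant version $\bps^T\subset\cH^T$ is closed under the supercommutator. Passing from relative to absolute cohomology gives an algebra homomorphism from $\cH^T$ to the equivariant Hall algebra of $Q$ with zero potential \cite[Proposition 4.4]{bd}.

\begin{definition}
The \emph{BPS Lie algebra} of $X$ is the Lie superalgebra $\bps(X)=\bps^T\otimes_{H^*(BT)}\C$, where $H^*(BT)\to\C$ is evaluation at $\xi$.
\end{definition}

\section{Singularities: the results}\label{sec:res}

\subsection{The classification}

\begin{theorem}\label{thm:list}
Let $\xi$ be a nondegenerate divergence-free semisimple vector field on a cDV singularity. After a formal change of coordinates and a rescaling of $\xi$, the pair is an entry of Table~\ref{tab}.
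\end{theorem}

This is proved in Section~\ref{sec:normal}.

\subsection{The main correspondence}

\begin{theorem}\label{thm:main}
Let $(\bar X,\xi)$ be an entry of Table~\ref{tab}, and let $\g$ be the Lie superalgebra in its row.
\begin{enumerate}
\item The singularity $\bar X$ has a resolution. The datum of any resolution $X$ is a Cartan datum, and its contragredient algebra is $\g$.
\item The resolutions of $\bar X$ are in bijection with the Borel subalgebras of $\g$ with a fixed even part. The curves in the central fibre correspond to the simple roots, and flops to odd reflections. A simple root is white, grey or black according as its curve has normal bundle
\[
\cO\oplus\cO(-2),\qquad\cO(-1)\oplus\cO(-1)\qquad\text{or}\qquad\cO(1)\oplus\cO(-3).
\]
\item For $\theta$ outside finitely many hyperplanes, $B\mapsto[B]$ is a bijection from the $\theta$-stable objects of $\cC(X)$ to the indivisible positive roots of $\g$. The dimension of $\Ext^1(B,B)$ is $1$, $0$ or $2$ according as $[B]$ is white, grey or black.
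\item There is an isomorphism of $L$-graded Lie superalgebras $\bps(X)\cong\n^+$.
\end{enumerate}
\end{theorem}

\begin{proof}
Resolutions are constructed in Section~\ref{sec:resol}, where their curves are also described. The stable objects are found by tilting in Section~\ref{sec:stable}, and Section~\ref{sec:count} uses them to compute the dimension of $\bps(X)$. Section~\ref{sec:shuffle} shows that the positive part of the contragredient algebra is a subquotient of $\bps(X)$. These results are compared in Section~\ref{sec:end}, which completes the proof.
\end{proof}

\begin{remark}
Every basic Lie superalgebra occurs in the table. Apart from the symmetries of the parameter $\alpha$, the only repetitions are $\mathfrak{so}(5)=\fsp(4)$ and $\osp(4|2)=D(2,1;1)$. In both cases the two equations differ by a linear substitution. Conversely, Section~\ref{sec:end} recovers $\g$ from the singularity alone, up to the value of $\alpha$. So the correspondence is one-to-one, with the whole family $D(2,1;\alpha)$ living on $\C^3/(\Z/2)^2$.
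\end{remark}

\begin{remark}
The singularity $x^2+y^3+yz^2w=0$ thus has six resolutions. Each has four exceptional curves over the origin and $18$ stable sheaves. The singularity $x^2+y^3+z^3w^2=0$ has four resolutions. Each has three such curves, $13$ stable sheaves and a BPS Lie algebra of dimension $14$.

The degree of a Du Val equation is the Coxeter number, and this too extends. The ratio $-h/a_w$ equals $m-n$ for $\fsl(m|n)$ and $M-2n-2$ for $\osp(M|2n)$. In the last eight rows it equals $0,3,2,4,9,12,18,30$. These are the dual Coxeter numbers.
\end{remark}

\section{Proofs}\label{sec:pfs}

\subsection{Normal forms}\label{sec:normal}

In this section we prove Theorem~\ref{thm:list}. The flow of $\xi$ generates a torus, so the splitting lemma and Weierstrass preparation can be carried out with eigenfunctions of $\xi$. So can the following reduction of Arnold \cite{ar}.

\smallskip\noindent
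$(*)$ Suppose that $F=F_0+(\text{terms of higher degree})$ for some positive grading of the variables, with $F_0$ homogeneous. Then the higher terms can be reduced modulo the Jacobian ideal of $F_0$. Indeed, a term $\sum v_i\partial_iF_0$ is removed by $x_i\mapsto x_i-v_i$, at the cost of terms of still higher degree.

\smallskip
Suppose first that the quadratic part of $F$ has rank at least two. Splitting off an invariant hyperbolic plane gives $F=xy+g(z,w)$. Then $a_z+a_w=0$, and nondegeneracy gives $a_z\ne0$. The series $g$ is nonzero, since $\bar X$ is normal. Hence $g$ is $z^mw^n$ times a unit in $\C[[zw]]$. The unit can be absorbed into $x$, and we get the first row.

Otherwise $F=x^2+g(y,z,w)$, with
\[
a_x=h/2,\qquad a_y+a_z+a_w=h/2.
\]
The cubic part $g_3$ is nonzero, since the singularity is cDV.

\smallskip\noindent
\emph{Case 1: the plane cubic $g_3=0$ has a smooth point fixed by $\xi$.} Choose eigencoordinates in which the point is $(1:0:0)$ and its tangent is $z=0$. For the degrees $(5,3,4,4)$, the lowest part of $F$ is $x^2+zy^2$. By $(*)$ we may assume that
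\[
F=x^2+zy^2+y\,k(w)+l(z,w).
\]
The weights satisfy $a_z=-2a_w$. They are nonzero by nondegeneracy, so we take $(a_z,a_w)=(2,-1)$. Put $\sigma=zw^2$.

If $k=0$, then $l\ne0$ by normality, so $l$ is $z^aw^b$ times a unit in $\C[[\sigma]]$. Dividing $F$ by the unit and rescaling $x,y$ gives the second or third row.

If $k\neq0$, we may take $k=w^n$. Then $h=-2n-2$, so $l=w^{2n+2}l_0(\sigma)$. Solve $\sigma v^2+v+l_0=0$ for $v\in\C[[\sigma]]$. The substitution $y\mapsto y+w^{n+2}v$ turns $F$ into $x^2+zy^2+(1+2\sigma v)yw^n$. Rescaling $w$ gives the fourth row.

\smallskip\noindent
\emph{Case 2: there is no such point.} The weights $a_y,a_z,a_w$ are not all equal, since they would then vanish. On a two-dimensional eigenspace $g_3$ has no simple root, so we can choose coordinates in which it restricts to zero or to the cube of a coordinate.

Now $g_3$ contains no monomial such as $y^2z$. If it did, then either $y^3$ would be absent and $(1:0:0)$ would be a smooth fixed point, or $a_y=a_z$, against our choice of coordinates. For the second reason, $g_3$ also contains at most one cube. So $g_3=cy^3+c'yzw$.

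If $c'\ne0$, then $h=h/2$, so $h=a_x=0$. The other three weights are nonzero, so $c=0$. The Jacobian algebra of $yzw$ is spanned by pure powers, and no nonconstant pure power has weight zero. By $(*)$, $F=x^2+yzw$.

If $c'=0$, write $F=x^2+y^3+y\,g_1(z,w)+g_0(z,w)$, with $g_1$ of order at least $3$ and $g_0$ of order at least $4$. Nondegeneracy gives $h\ne0$, and $a_z+a_w=h/6$. The cDV condition says that $g_1$ has order $3$ or $g_0$ has order at most $5$. The monomial $z^2w^2$ has weight $h/3$ and cannot occur in $g_0$. So, up to exchanging $z$ and $w$, the series $F$ contains one of the monomials $\nu$ below. Each $\nu$ determines the weights. The invariant monomials in $z,w$ are then the powers of $\sigma$, and the monomials $y^cz^aw^b$ of weight $h$ with $c\le1$ are the products of those in the last line with powers of $\sigma$.
\[
\begin{array}{c|ccccccc}
\nu& yz^3& yz^2w& z^4& z^3w& z^5& z^4w& z^3w^2\\ \hline
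\sigma& zw^4& z^2w^3& zw^3& z^3w^5& zw^6& z^2w^5& z^3w^4\\
& \nu,\,z^5w^2& \nu,\,z^2& \nu,\,yz^3w& \nu,\,yz^4w^4& \nu,\,yz^4w^4& \nu,\,yz^4w^4& \nu,\,yz
\end{array}
\]
The quadratic monomials $z^2$ and $yz$ do not occur in $F$. Grade $F_0=x^2+y^3+\nu$ with $\deg z=\deg w$. All the remaining monomials other than $\nu$ have higher degree than $F_0$, and they lie in its Jacobian ideal. In the last five columns this is because they are divisible by $\partial_z\nu$. In the first two columns $\nu=y\nu_1$, and they are divisible by $y\,\partial_z\nu_1$ or $\nu_1\partial_z\nu_1$, both of which lie in the ideal. Monomials with $c\geq2$ reduce to those with $c\le1$ modulo $\partial_yF_0$. By $(*)$ we may assume $F=F_0$, which gives the last seven rows. \qed

\subsection{Resolutions and their curves}\label{sec:resol}

To \emph{fold} a Dynkin diagram by an automorphism, replace each orbit of simple roots by its average. An orbit consisting of two adjacent nodes is coloured black, meaning that twice its average is also a root. Thus $A_{2n-1}$, $A_{2n}$, $D_{m+1}$ and $E_6$ fold by their involutions to $C_n$, $BC_n$, $B_m$ and $F_4$. The diagram $D_4$ folds by triality to $G_2$.

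\begin{lemma}\label{lem:slices}
Take the transversal Dynkin diagrams along the singular curves of $\bar X$, and fold them by their monodromy. The result is the diagram in the last column of Table~\ref{tab}. In particular, the rank of that diagram is the number of exceptional divisors in any resolution.
\end{lemma}

\begin{proof}
This is clear for $xy+z^mw^n$ and $x^2+yzw$. In the other rows, every singular curve meets a slice $w=c$ or $z=c$ with $c\ne0$, because $\{t=0\}$ has an isolated singularity.

For $x^2+zy^2+z^aw^b$, the slice $w=c$ has type $D_{a+1}$, where $D_2=2A_1$ and $D_1$ is empty. Its monodromy multiplies $x$ and $y$ by $(-1)^b$, so it acts nontrivially on the diagram exactly when $b$ is odd. The slice $z=c$ has type $A_{b-1}$. Its monodromy exchanges the factors of $x^2+cy^2$, and so reverses the diagram. For $x^2+zy^2+yw^n$, only the slice $z=c$ is singular. It has type $A_{2n-1}$, and is reversed for the same reason.

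In the last seven rows, the slices $w=c$ have types $D_4$, $D_4$, $D_4$, $E_6$, $E_6$, $E_7$, $E_8$. The legs of $D_4$ correspond to the factors of $y^3+cyz^2$, $y^3+c^2z^3$ and $y^3+cz^3$, so the monodromy has order $2$, $3$ and $3$. In the row $F_4$ it exchanges the factors of $x^2+cz^4$, and so the two ends of $E_6$. In the last three rows it is trivial. The slice $z=c$ is singular only for $F(4)$, with type $A_1$, and for $G(3)$, with type $A_2$. In the latter case the monodromy exchanges the factors of $x^2+c^3w^2$.
\end{proof}

Inspection of the weights shows that the zero of $\xi$ on $\bar X$ is isolated, except possibly in the first row, and in the second row with $m=n+2$. In these cases the zero locus is at most a coordinate axis. This axis lies in $\{t=0\}$, so $\bar X$ is smooth along it away from the origin.

The key point of this section is that Table~\ref{tab} is closed under partial resolution.

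\begin{lemma}\label{lem:hered}
Let $X'\to\bar X$ be projective, birational, crepant and $T$-equivariant, with $X'$ normal. Let $P\in X'$ be a singular point fixed by $T$. Then the germ $(X',P)$ with its vector field is an entry of Table~\ref{tab}, provided that $a_x=a_y=0$ is allowed in the first row.
\end{lemma}

\begin{proof}
The germ is cDV, and $\xi$ is divergence-free on it. If $\xi$ is nondegenerate at $P$, apply Theorem~\ref{thm:list}.

Suppose that it is degenerate. The fixed locus of $X'$ has dimension at most one. So exactly two weights vanish, and the fixed scheme is a plane curve singular at $P$. This curve is reduced, because $X'$ is smooth at its generic points. Its branches are components of the central fibre, together with at most one more, the strict transform of the fixed axis. The coordinate of that axis is a local parameter on this last branch and vanishes on all the others. So the branches are smooth, with independent tangent lines. As they lie in a plane, they form an ordinary node.

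Splitting off the plane of weight zero gives $F=xy+g(z,w)$ with $a_z=-a_w\neq0$. As in Section~\ref{sec:normal}, this leads to the first row.
\end{proof}

\begin{proposition}
The singularity $\bar X$ has a resolution.
\end{proposition}

\begin{proof}
Let $X$ be a $\Q$-factorial terminalization, and suppose that $P$ is a singular point. It is isolated, hence fixed by $\TT$. By Lemma~\ref{lem:slices}, the only isolated singularity in the table is the node. So $P$ is a node $u_1u_2=v_1v_2$, and we may take the coordinates to be $\TT$-eigenfunctions.

Since $\TT$ has rank at least two, some $u_i$ and some $v_j$ have independent $\TT$-weights, say $u_1$ and $v_1$. Restrict the functions on an invariant affine neighbourhood of $P$ to the formal plane $u_2=v_2=0$. The only weight vectors in $\C[[u_1,v_1]]$ are multiples of monomials, so the image is $\C[u_1,v_1]$. The formal plane is therefore the germ of an algebraic surface. This surface is not $\Q$-Cartier at $P$, a contradiction.
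\end{proof}

\begin{proposition}\label{prop:curves}
Every curve $C_i$ on a resolution $X$ is of one of the following types.
\begin{itemize}
\item \emph{White:} $N_i=\cO\oplus\cO(-2)$, and $H^0(N_i)$ has nonzero weight.
\item \emph{Grey:} $N_i=\cO(-1)\oplus\cO(-1)$.
\item \emph{Black:} $N_i=\cO(1)\oplus\cO(-3)$, and the weights of $H^0(N_i)$ are a nonzero multiple of $(2,-1)$. Some first-order deformation of $C_i$ is obstructed at second order.
\end{itemize}
Contracting a white or black curve contracts a prime divisor $D$. The components of the general fibre of $D$ have class $\alpha_i$, and $D\cdot\alpha_i$ equals $-2$ or $-1$ respectively.

Moreover $(\alpha_i,\alpha_i)=0$ exactly when $C_i$ is grey. For $i\neq j$, we have $(\alpha_i,\alpha_j)\neq0$ exactly when $C_i$ meets $C_j$. In particular, the datum of $X$ is a Cartan datum.
\end{proposition}

\begin{proof}
We begin with two local models. All resolutions of $xy+z^mw^n$ are toric, since flops of toric resolutions are toric. The central fibre is a chain of $m+n-1$ curves, and its $m+n$ toric fixed points are labelled by the factors of $z^mw^n$. Near a point labelled $z$ there are coordinates $u,v,w$ with $z=uv$, in which the chain runs along the $u$- and $v$-axes. Points labelled $w$ are described symmetrically. A curve joining different labels is grey. A curve joining equal labels moves in a ruled surface, and $H^0(N)$ has weight $a_w$ or $a_z$.

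The singularity $x^2+zy^2+w^3$ is resolved by blowing up the $z$-axis. The exceptional divisor $D$ is a family of line pairs, degenerating to a double line $C$, and $D\cdot C=-1$. The curve $C$ is covered by charts with coordinates $(s,x_1,z)=(y/w,x/w,z)$ and $(1/s,x_2,y)=(w/y,x/y,y)$, glued by
\[
x_2=s^{-1}x_1,\qquad y=-s^3z-sx_1^2 .
\]
So $N_C=\cO(1)\oplus\cO(-3)$. The section $x_1=c_0+c_1s$ defines a deformation of $C$ exactly when $c_0^2=c_0c_1=0$, with $z=-c_1^2$. The weights of $c_1$ and $c_0$ are $a_z/2$ and $a_w/2$. Hence $C$ is black. It does not flop, so this resolution is unique.

Now contract $C_i\subset X$. By Lemma~\ref{lem:hered}, its image is a singularity from the table, resolved with a single curve in the central fibre. Exceptional divisors are numerically independent, so there is at most one. By Lemma~\ref{lem:slices}, the singularity is in the first row or is $x^2+zy^2+w^3$. This gives the three types. The claim about $(\alpha_i,\alpha_i)$ follows from \eqref{eq:form}.

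Suppose that $C_i$ and $C_j$ meet at $P$. Let $t_i,t_j$ be their tangent weights, and let $t_0=-t_i-t_j$ be the third weight of $T_PX$. The Koszul resolution gives $s_{ij}+s_{ji}=t_i+t_j$, so
\begin{equation}\label{eq:adj}
(\alpha_i,\alpha_j)=-t_0 .
\end{equation}
If $t_0=0$, then a fixed curve other than $C_i$ and $C_j$ passes through $P$. Contracting $C_i\cup C_j$ then gives an entry of the table on which $\xi$ has a non-isolated zero, and which has at most two exceptional divisors. The second row with $m=n+2$ has $m\geq3$, and so more than two. Hence the entry is in the first row. But there $t_0$ is $a_z$ or $a_w$, which is nonzero.
\end{proof}

\subsection{The tilting argument}\label{sec:stable}

The category $\cC(X)$ is the heart of a t-structure on the complexes which are supported on the central fibre and have no cohomology. Its \emph{tilt at $S_i$} is the heart generated by $S_i[1]$ and the objects $E\in\cC(X)$ with $\Hom(E,S_i)=0$.

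\begin{lemma}\label{lem:mut}
Let $X'$ be the flop of $X$ in $C_i$ if $C_i$ is grey, and let $X'=X$ otherwise. There is a $\TT$-equivariant equivalence $\Phi\colon D^b(X')\to D^b(X)$ taking $\cC(X')$ to the tilt of $\cC(X)$ at $S_i$. The simple objects of this tilt have classes $-\alpha_i$ and $r_{\alpha_i}(\alpha_j)$ for $j\ne i$.
\end{lemma}

\begin{proof}
Let $P_0,\dots,P_r$ be the indecomposable summands of the algebra $A$ from Lemma~\ref{lem:quiver}. Replace $P_i$ by the cokernel of its minimal left approximation by sums of the other $P_j$. The result is a tilting module of projective dimension one, whose endomorphism ring is that of the mutation of $M$ at $M_i$ \cite[\S6]{iw}. By \cite[Theorem 1.2]{we}, this ring is Van den Bergh's algebra of the flop if $C_i$ flops, and the mutation is $M$ itself otherwise. These results are stated over the completion of $R$. They apply over $R$, equivariantly, since the approximation can be chosen homogeneous. This defines $\Phi$.

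A nilpotent module receives no maps from the tilting module exactly when it is an iterated extension of $S_i$. So the new heart is the tilt at $S_i$. Since the $P_j$ with $j\ne i$ are unchanged, the new simple objects have classes $-\alpha_i$ and $\alpha_j+b_j\alpha_i$.

If $C_i$ is grey, they are $S_i[1]$ and the universal extensions of the $S_j$ by $S_i$. Thus $b_j=\dim\Ext^1(S_j,S_i)$, which agrees with \eqref{eq:refl} by Proposition~\ref{prop:curves}. Otherwise $X'=X$ and $\Phi$ preserves the form. The equation $(\alpha_j+b_j\alpha_i,-\alpha_i)=(\alpha_j,\alpha_i)$ then gives \eqref{eq:refl}.
\end{proof}

For grey $C_i$, these are also the classes of the curves of the Atiyah flop $X'$, when $H_2(X')$ is identified with $H_2(X)$ by strict transform of divisors. So this identification preserves the form.

Call $\theta$ \emph{generic} if non-proportional classes from the finite set in Lemma~\ref{lem:quiver}(2) have different slopes.

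\begin{proposition}\label{prop:stable}
For generic $\theta$, the category $\cC(X)$ has finitely many stable objects $B_1,\dots,B_N$, with distinct slopes $\mu_1<\dots<\mu_N$. There are hearts $\cA_0=\cC(X),\cA_1,\dots,\cA_N$ such that $B_k$ is simple in $\cA_{k-1}$ and $\cA_k$ is the tilt of $\cA_{k-1}$ at $B_k$. Each $\cA_k$ is the image of $\cC(X_k)$, for some resolution $X_k$, under a composite of the equivalences of Lemma~\ref{lem:mut}.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:quiver}(2), stable objects have finitely many slopes $\mu_1<\dots<\mu_N$. Let $\cA_k$ be generated by the semistable objects of slope greater than $\mu_k$, and the shifts $E[1]$ of those of slope at most $\mu_k$.

Assume that $\cA_{k-1}$ has the stated form. Stable objects of slope $\mu_k$ have the least phase in $\cA_{k-1}$, so they are simple in it. Their classes are proportional, while the simple objects of $\cA_{k-1}$ have independent classes. So there is only one, $B_k$. The heart $\cA_k$ is the tilt at $B_k$, and Lemma~\ref{lem:mut} completes the induction.
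\end{proof}

Each $B_k$ thus corresponds to a curve on $X_{k-1}$. We give $B_k$ the colour of that curve, and write $\beta_k=[B_k]$.

\subsection{Counting BPS states}\label{sec:count}

\begin{proposition}\label{prop:count}
The space $\bps_d$ is one-dimensional for $d=\beta_k$. It is even if $B_k$ is white, and odd otherwise. It is one-dimensional and even for $d=2\beta_k$ with $B_k$ black. It vanishes for all other $d$. The same holds for $\bps(X)_d$.
\end{proposition}

\begin{proof}
We compute $\cH^{ss}_d$. Push $\varphi$ forward to the coarse space of semistable representations of $Q$, which is projective over the affine quotient. The subgroup $\lambda$ contracts the affine quotient to its origin. So $\cH_d^{ss}$ is the cohomology of this pushforward on the fibre over the origin.

The pushforward is supported on polystable $\Lambda$-modules, and the fibre consists of nilpotent representations. By Proposition~\ref{prop:stable}, $\cH^{ss}_d$ vanishes unless $d=\ell[B]$ with $B=B_k$. In that case it is the stalk of the pushforward at $B^{\oplus\ell}$.

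By Luna's theorem, this stalk can be computed on the linear slice $V=\Ext^1_{\C Q}(B,B)\otimes\gl_\ell$ with its $\GL_\ell$-action. As $B$ is $\TT$-equivariant, the slice can be chosen $\TT$-invariant. The restriction $f$ of $\tr W$ to $V$ has $\TT$-weight $\kappa$, and is the trace of a noncommutative polynomial independent of $\ell$. Its Hessian has kernel $V_0=\Ext^1_\Lambda(B,B)\otimes\gl_\ell$. The formal splitting lemma, applied equivariantly for $\GL_\ell\times\TT$, puts $f$ in the form $q+g$. Here $q$ is a nondegenerate quadratic form on a complement of $V_0$, and $g$ is a series on $V_0$ of order at least three.

If $B$ is grey, then $V_0=0$. If $B$ is white, then $V_0=\gl_\ell$ has a single nonzero weight, so the $T$-invariant series $g$ vanishes. If $B$ is black, then $V_0$ consists of pairs of matrices $(Y_1,Y_2)$, and $T$-invariance allows only terms of bidegree $(j,2j)$. The cubic term is $c\tr(Y_1Y_2^2)$, and $c\ne0$ because $B$ is obstructed at second order. Terms of bidegree $(j,2j)$ therefore have $\TT$-weight $j\kappa$. Hence $g=c\tr(Y_1Y_2^2)$.

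In all cases $q+g$ is a polynomial. Write the formal coordinate change as a combination of finitely many polynomial covariants $V\to V$, with coefficients in the completed ring of invariants. The condition that it transforms $f$ into $q+g$ is a polynomial equation in these coefficients. By Artin approximation and Luna's fundamental lemma, such a change exists over an \'etale neighbourhood of the origin in $V/\!/\GL_\ell$. So we may replace $f$ by $q+g$. By homogeneity and the Thom--Sebastiani theorem, $\cH^{ss}_d$ is then the vanishing cycle cohomology of $g$ on $[V_0/\GL_\ell]$.

Let $v$ record the degree and $s$ the multiplicity $\ell$, and put $(v)_a=\prod_{j=1}^a(1-v^{2j})$. For white and grey $B$, the Poincar\'e series are respectively
\[
E_0(s)=\sum_{a\geq 0}\frac{s^a}{(v)_a}=\prod_{j\ge0}\frac1{1-v^{2j}s},\qquad
E_1(s)=\sum_{a\geq 0}\frac{v^{a^2}s^a}{(v)_a}=\prod_{j\ge0}(1+v^{2j+1}s).
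\]
For black $B$, the fibre $g^{-1}(1)$ is an affine bundle over $\{Y_2^2\neq0\}$. So we need the equivariant cohomology of $\gl_\ell$ with supports in $\{Y_2^2=0\}$, with degrees lowered by $\ell^2$. Consider the orbit with $a$ Jordan blocks of size one and $b$ of size two. It has codimension $a^2+2ab+2b^2$, and its stabilizer has reductive part $\GL_a\times\GL_b$. The Gysin sequences split for reasons of parity, and $2(a^2+2ab+2b^2)-(a+2b)^2=a^2$. The series is therefore
\[
\sum_{a,b\geq 0}\frac{v^{a^2}s^{a+2b}}{(v)_a(v)_b}=E_1(s)E_0(s^2).
\]

By (H2), the Poincar\'e series of $\cH$ is the product of these series over $B_1,\dots,B_N$. By (H1), it determines the graded dimensions of $\bps$, which are as stated. Finally $\dim\bps_d\le1$, so $\bps^T_d$ is free over $H^*(BT)$ on a lift of a basis of $\bps_d$. This gives the statement for $\bps(X)$.
\end{proof}

\subsection{A shuffle computation}\label{sec:shuffle}

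Let $\g(X)$ be the contragredient algebra of the datum of $X$, and let $\n^+(X)$ be its positive part. The proof below adapts the classical use of skew derivations in quantum groups. For related uses of the asymptotics of shuffle elements, see \cite{jn}.

\begin{proposition}\label{prop:shuffle}
The algebra $\n^+(X)$ is a quotient of a subalgebra of $\bps(X)$, compatibly with the $L$-grading and the parity.
\end{proposition}

\begin{proof}
Evaluated at $\xi$, the Hall algebra of $Q$ with zero potential is a shuffle algebra $\cS$ \cite[Theorem 2]{ks}. Here $\cS_d$ consists of the polynomials in $d_j$ variables for each vertex $j$, symmetric in the variables of each vertex. For $U\in\cS_d$ and $U'\in\cS_e$,
\[
U*U'=(-1)^{\psi(d,e)}\sum_{\rm shuffles}U(\mathbf y)\,U'(\mathbf y')\prod_{y,y'}\zeta_{[y][y']}(y'-y),\qquad
\zeta_{ij}(x)=x^{-\delta_{ij}}\prod_{a\colon i\to j}(x+w_a).
\]
In this formula $[y]$ is the vertex of the variable $y$, and $w_a$ is the weight of the arrow $a$. (The opposite sign convention for weights would only rescale the form.)

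By (H3) there is a Lie homomorphism $\bps(X)\to\cS$. We claim that its image contains the constants $1_i\in\cS_{\alpha_i}$. If $C_i$ is white or grey, then $\tr W$ vanishes on $\Rep_{\alpha_i}(Q)$, and the claim is clear. If $C_i$ is black, then $\tr W=cy_1y_2^2$ on $\Rep_{\alpha_i}(Q)=\C^2$, as in Section~\ref{sec:count}. The torus $T$ acts transitively on the fibre $\{cy_1y_2^2=1\}\cong\C^*$. So the image of the relative group $H^2_T$ is spanned by the character of $y_2$, which is nonzero at $\xi$.

Define $\rho\colon\tilde\n\to\cS$ by $\rho(e_i)=1_i$. It remains to show that $\ker\rho$ maps to zero in $\n^+(X)$.

Fix $i$. For $U\in\cS_d$, single out a variable $x$ at the vertex $i$, and put
\[
\partial U=(-1)^{\psi(\alpha_i,d-\alpha_i)}\,U\Big/\prod_{y\ne x}\zeta_{i[y]}(y-x)\ \in\ \cS_{d-\alpha_i}((x^{-1})).
\]
Put $\partial U=0$ if $d_i=0$. Separating the shuffles according to the factor containing $x$ gives
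\[
\partial(U*U')=\partial U*U'+(K_dU)*\partial U',\qquad
K_d=(-1)^{\psi(d,\alpha_i)+\psi(\alpha_i,d)}\prod_y\frac{\zeta_{[y]i}(x-y)}{\zeta_{i[y]}(y-x)},
\]
where $y$ runs over the variables of $U$. We have $\zeta_{ij}(x)=x^{-\chi(\alpha_i,\alpha_j)}(1+s_{ij}x^{-1}+\cdots)$. So \eqref{eq:form} and \eqref{eq:psi} give
\[
K_d=(-1)^{p(d)p(\alpha_i)}\big(1+(\alpha_i,d)\,x^{-1}+O(x^{-2})\big).
\]

For homogeneous $a\in\tilde\n$, write $[f_i,a]=a'-c(a)H_i$, where $a'\in\tilde\n$ and $c(a)$ is the coefficient of $e_i$ in $a$. We claim that
\begin{equation}\label{eq:asym}
\partial\rho(a)=c(a)+\rho(a')\,x^{-1}+O(x^{-2}).
\end{equation}
This holds for the generators. Assume it for $a$ and $b$, of degrees $d$ and $e$, and put $\varepsilon=(-1)^{p(d)p(\alpha_i)}$. In $\partial\rho([a,b])$ the constant terms cancel. The coefficient of $x^{-1}$ is the image under $\rho$ of
\[
[a',b]+\varepsilon[a,b']-c(a)(\alpha_i,e)\,b+\varepsilon\,c(b)(\alpha_i,d)\,a .
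\]
By the Jacobi identity this equals $[f_i,[a,b]]$, which proves \eqref{eq:asym}.

The graded ideal $\ker\rho$ is zero in the degrees $\alpha_j$. By \eqref{eq:asym}, it is stable under every $\operatorname{ad}f_i$. It is thus an ideal of $\tilde\g$ meeting $\mathfrak h$ trivially, and so it vanishes in $\g(X)$.
\end{proof}

\subsection{Identifying the superalgebra}\label{sec:end}

By Propositions~\ref{prop:count} and~\ref{prop:shuffle}, the algebra $\g(X)$ is finite dimensional, hence basic. Let $\Delta$ be its set of roots. We prove parts (2)--(4) of Theorem~\ref{thm:main} with $\g(X)$ in place of $\g$, and then show that $\g(X)\cong\g$.

\smallskip\noindent
\emph{Parts (3) and (4).} By Lemma~\ref{lem:mut}, (R2) and induction on $k$, the classes of the simple objects of $\cA_k$ form a base of $\Delta$. So each $\beta_k$ is an indivisible positive root. By Proposition~\ref{prop:curves}, it is isotropic exactly when $B_k$ is grey. By Proposition~\ref{prop:shuffle}, its parity is that of $\bps(X)_{\beta_k}$. Hence $\beta_k$ has the same colour as $B_k$. In particular, $2\beta_k$ is a root when $B_k$ is black.

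Thus $\n^+(X)$ is nonzero in every degree in which $\bps(X)$ is nonzero. The graded pieces of $\bps(X)$ have dimension at most one, so the subquotient in Proposition~\ref{prop:shuffle} is all of $\bps(X)$. This proves (4). It also shows that the $\beta_k$ are all the indivisible positive roots, which proves (3).

\smallskip\noindent
\emph{Part (2).} The flopping curves are the grey ones, and any two resolutions are connected by flops. By Lemma~\ref{lem:mut} and (R2), the nef cones of the resolutions are therefore the chambers reached from the nef cone of $X$ by odd reflections. These are the chambers in the convex cone
\[
\mathcal K=\{\theta:\ \theta(\beta)\ge0\text{ for all positive }\beta\in\Dre\}.
\]
They correspond to the Borel subalgebras with the given even part. A resolution is determined by its nef cone, so we obtain the bijection.

It remains to match the colour of a non-grey curve $C'$ on a resolution $X'$ with that of its class. Choose a generic $\theta$ which is ample on $X'$ and close to an interior point of the facet $[C']^\perp$. The functional $\theta-\mu\hgt$ is positive on $\cA_k$ for $\mu_k<\mu<\mu_{k+1}$. For $\mu\le0$ it stays in the interior of $\mathcal K$, so only grey tilts occur in this range. The resolution reached at $\mu=0$ is thus $X'$, and the next wall is $[C']^\perp$. So $C'$ corresponds to one of the $B_k$, and the colours agree by the previous step.

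\smallskip\noindent
\emph{Part (1).} For an exceptional prime divisor $D$, let $\gamma_D\in L$ be the class of a component of its general fibre. The simple roots of $\Dre$ define the facets of $\mathcal K$. So they are the classes of the white and black curves on the various resolutions. By Proposition~\ref{prop:curves}, each of them is some $\gamma_D$, and it is black exactly when $D\cdot\gamma_D=-1$. Conversely every $\gamma_D$ occurs. Indeed $D$ is not nef on any resolution, so the minimal model program for $K_X+\varepsilon D$ contracts $D$ after finitely many flops.

Let $\tau\in\{y,z,w\}$ be the coordinate used in Lemma~\ref{lem:slices} to slice the singular curve under $D$; for $x^2+yzw$ and in the first row, it is the coordinate of that axis. The general fibre of $\tau\colon D\to\mathbb A^1$ is a monodromy orbit of $o_D$ exceptional curves in the resolved slice. So the special fibre $D_0$ has class $o_D\gamma_D$. Apply $\Ext^*(-,E)$ to the equivariant resolution
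\[
0\longrightarrow\cO_D\stackrel{\tau}\longrightarrow\cO_D\longrightarrow\cO_{D_0}\longrightarrow0,
\]
and use $\sum_k(-1)^k\dim\Ext^k(\cO_D,E)=-D\cdot[E]$. This gives
\[
(\gamma_D,\beta)=-\frac{a_\tau}{o_D}\,D\cdot\beta\qquad\text{for all }\beta\in L .
\]
Hence the classes $\gamma_D$ over different singular curves are orthogonal. Over one curve, their Gram matrix is $a_\tau$ times that of the orbit averages of the simple roots of the slice. Also, $D\cdot\gamma_D=-1$ exactly when the orbit consists of two adjacent nodes. By Lemma~\ref{lem:slices}, the root system $\Dre$ of $\g(X)$ is the one in the table.

By (R3), this identifies $\g(X)$ with $\g$ except in the following cases.
\begin{itemize}
\item \emph{The first row.} By the toric description and \eqref{eq:adj}, we can write $\alpha_i=\eta_i-\eta_{i+1}$ with the $\eta_i$ orthogonal, $m$ of them of norm $a_w$ and $n$ of norm $a_z=-a_w$. The root $\alpha_i$ is odd when the two norms differ. This is a Cartan datum of $\fsl(m|n)$.
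\item \emph{Type $C_n$ with $n\ge2$.} The rank of $L$ is $n+\operatorname{rk}\operatorname{Cl}(R)$. For $x^2+zy^2+yw^n$ and $x^2+zy^2+w^{2n}$, we have $R[1/y]=\C[x,y^{\pm1},w]$, and the divisor $y=0$ has one and two components respectively. So $L$ has rank $n$ and $n+1$, which gives $\fsp(2n)$ and $\osp(2|2n)$. The equation of $\osp(5|0)$ is that of $\fsp(4)$ with the variables renamed.
\item \emph{The equation $x^2+zy^2+z^2w^2$.} The roots of $A_3$ and $A_1$ have norms in the ratio $a_w:a_z=-1:2$. In $\fsl(4|2)$ the ratio is $-1:1$, so $\g(X)=\osp(6|2)$.
\item \emph{Type $3A_1$.} For $x^2+yzw$, the three norms are $2a_y,2a_z,2a_w$. This gives $D(2,1;\alpha)$, and includes the case of $\osp(4|2)$.
\end{itemize}
The proof of Theorem~\ref{thm:main} is complete. \qed

\end{document}
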